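\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\hgt}{ht}

\title{Admissible homomorphisms between Artin--Tits groups are injective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every LCM-homomorphism between Artin--Tits groups is injective, with no hypothesis on the source or the target. The same holds for the homomorphism defined by any admissible partition in the sense of M\"uhlherr. We also prove that, in every Artin--Tits group, the subgroup fixed by a group of graph symmetries is an Artin--Tits group. The proofs use spherical twists and adapt the harmonic heights recently introduced for the $K(\pi,1)$ conjecture.
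\end{abstract}

\maketitle

\section*{Introduction}

Let $(m_{s,t})$ be a Coxeter matrix on a finite set $S$, and write $[a,b\rangle^m$ for the product $aba\cdots$ of $m$ factors. The Artin--Tits group of this matrix is
\[
A_S=\langle\, \sigma_s\ (s\in S)\mid [\sigma_s,\sigma_t\rangle^{m_{s,t}}=[\sigma_t,\sigma_s\rangle^{m_{s,t}}\ \ (m_{s,t}<\infty)\,\rangle .
\]
We write $A_S^+$ for its positive monoid, $W_S$ for its Coxeter group and $\Gamma_S$ for its Coxeter graph. A subset $T\subset S$ generates a standard parabolic subgroup $A_T$, and is called \emph{spherical} if $W_T$ is finite. Reduced words lift each $w\in W_S$ to an element $\sigma_w\in A_S^+$, and these lifts are the \emph{reduced} elements. For $T$ spherical, $\Delta_T$ is the lift of the longest element of $W_T$.

\begin{definition}\label{def:adm}
Let $A_S$ and $A_{S'}$ be Artin--Tits groups. A map $p$ from $S$ to the non-empty subsets of $S'$ is \emph{admissible} if, for all distinct $s,t\in S$:
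\begin{itemize}
\item[(L0)] $p(s)\cap p(t)=\emptyset$;
\item[(L1)] $p(s)$ is spherical;
\item[(L2)] if $m=m_{s,t}<\infty$, then $p(s)\cup p(t)$ is spherical and
\[
[\Delta_{p(s)},\Delta_{p(t)}\rangle^{m}=[\Delta_{p(t)},\Delta_{p(s)}\rangle^{m}=\Delta_{p(s)\cup p(t)};
\]
\item[(A)] if $m_{s,t}=\infty$, then $[\Delta_{p(s)},\Delta_{p(t)}\rangle^{k}$ is reduced for every $k$.
\end{itemize}
The \emph{admissible homomorphism} $\varphi_p:A_S\to A_{S'}$ sends $\sigma_s$ to $\Delta_{p(s)}$.
\end{definition}

These are the homomorphisms that Castella \cite{Cas} attaches to the admissible partitions of M\"uhlherr \cite{Mu}. When $\Gamma_S$ has no infinite label they are the LCM-homomorphisms of Crisp \cite{Cr1}. The LCM-homomorphisms of Godelle \cite{God} satisfy, in place of (A), the axiom
\begin{itemize}
\item[(L3)] if $m_{s,t}=\infty$, then $\{u\}\cup p(t)$ is non-spherical for every $u\in p(s)$,
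\end{itemize}
and they are admissible by \cite[Lemme 2.5]{God}. The foldings used in \cite{CP,Par} are admissible too. Admissible homomorphisms are known to be injective on monoids and between groups of spherical type \cite{Cr1,Cas}. Godelle proved injectivity under (L3) when both groups are of type FC \cite[Th\'eor\`eme 0.4]{God}. Our main result removes both restrictions.

\begin{theorem}\label{thm:main}
Every admissible homomorphism $\varphi_p:A_S\to A_{S'}$ is injective. More precisely, for every $Y\subset S'$,
\[
\varphi_p^{-1}(A_Y)=A_Z,\qquad\text{where } Z=\{s\in S\mid p(s)\subset Y\}.
\]
\end{theorem}

Taking for $Y$ the union $p(T)$ of the $p(t)$, $t\in T$, gives the following, which settles Question 2 of \cite{God}.

\begin{corollary}
Every LCM-homomorphism is injective, and so is the map $gA_T\mapsto\varphi_p(g)A_{p(T)}$ that it induces between Deligne complexes.
\end{corollary}

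Let $G$ be a group of automorphisms of $\Gamma_{S'}$. The spherical $G$-orbits form an admissible partition of their union \cite{Mu}, \cite[\S2.3]{Cas}. So they index the generators of an Artin--Tits group $A_S$, which comes with an admissible homomorphism $\varphi:A_S\to A_{S'}$. The next statement was known in spherical type \cite{Mic,Cr2} and in type FC \cite{Cr2}; see \cite{JV} for fixed subgroups in large type.

\begin{theorem}\label{thm:fixed}
For every $A_{S'}$ and every $G$, the map $\varphi$ is an isomorphism from $A_S$ onto the subgroup of $A_{S'}$ fixed by $G$.
\end{theorem}

The closest earlier work consists of two preprints of OpenAI, which prove the $K(\pi,1)$ conjecture \cite{O1} and the parabolic intersection conjecture \cite{O2}. The second shows that a framed version of the categorical action of Heng and Licata \cite{HL} detects standard parabolic subgroups. As observed in \cite{HL}, faithfulness of such an action implies injectivity of the unfolding that defines it. Theorem \ref{thm:main} for these particular unfoldings should therefore not be regarded as new.

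We use no result of \cite{O1,O2}, but we take our strategy from them. One adds a framing vertex to the graph, lets the group act on the corresponding spherical object, counts composition factors with weights, and uses harmonic extensions of these counts as a height on cosets.

The new difficulty is that an admissible map carries no global system of weights. Each pair $\{s,t\}$ imposes its own, and these disagree around the cycles of $\Gamma_{S'}$. With infinite labels they can even disagree on a single component of some $p(s)$. We remove the first obstruction by passing to a covering of $\Gamma_{S'}$ and modifying it far from the frame. We remove the second by treating the label $\infty$ as if it were $8$. The local estimates of \cite{O1,O2} are replaced by a convexity argument that involves only the top cohomology object.

Section 1 collects the facts we need on Artin--Tits groups and spherical twists. Section 2 attaches a weighted graph to an admissible homomorphism. Section 3 introduces the heights and proves Theorems \ref{thm:main} and \ref{thm:fixed}.

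\section{Generalities}

\subsection{Artin--Tits groups}

We use the standard theory of root systems \cite{Bou} freely. By \cite{VdL}, $A_T$ is the Artin--Tits group of the submatrix on $T$, and $A_T\cap A_U=A_{T\cap U}$. If $T$ is spherical, order a coset $A_Tc$ by declaring $c'\le ac'$ for $a\in A_T^+$. This gives a lattice with finite intervals, in which the meet of $\sigma_s^{-1}c$ and $\sigma_t^{-1}c$ is $\Delta_{\{s,t\}}^{-1}c$ \cite{BS,Del}.

\begin{lemma}\label{lem:meet}
Let $R$ be an upper set in this lattice. Suppose that $\Delta_{\{s,t\}}^{-1}c\in R$ whenever $s,t\in T$ and $\sigma_s^{-1}c,\sigma_t^{-1}c\in R$. Then $R$ is closed under meets.
\end{lemma}

\begin{proof}
Let $c_1,c_2\in R$ have meet $c_0$ and join $c_3$. On the finite set $R\cap[c_0,c_3]$, the moves $c\to\sigma_s^{-1}c$ are locally confluent. By Newman's lemma, all maximal sequences of moves from $c_3$ end at the same element. It lies below $c_1$ and $c_2$, so it is $c_0$.
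\end{proof}

\subsection{Cartan matrices}

Inequalities between vectors are coordinatewise. We need the following consequences of the Perron--Frobenius theorem.

\begin{lemma}\label{lem:PF}
Let $C$ be a real symmetric matrix with diagonal entries $2$, with non-positive entries elsewhere, and with connected graph.
\begin{enumerate}
\item[(i)] If $C$ is positive definite, the entries of $C^{-1}$ are positive, and they are at least the corresponding entries of the inverse of any principal submatrix.
\item[(ii)] If $Ch\ge0$ and $Ch\neq0$ for some $h\ge 0$, then $C$ is positive definite. If $C\xi\ge\varepsilon\xi$ for some $\xi>0$, all eigenvalues of $C$ are at least $\varepsilon$.
\item[(iii)] If $C$ is not positive definite, then $C\eta\le0$ for some $\eta>0$.
\end{enumerate}
\end{lemma}

\subsection{Spherical twists}

From now on a \emph{graph} $\Omega$ is a locally finite, possibly infinite, Coxeter graph with labels in $\{2,3,\infty\}$. We regard these labels as $a_{uv}=0,1,2$ edges respectively. The simple roots $e_u$ satisfy $(e_u,e_u)=2$ and $(e_u,e_v)=-a_{uv}$, and $C_J$ is the matrix of this form on $J\subset\Omega$. The longest element of a spherical subset $J$ sends $e_u$ to $-e_{u^*}$ for $u\in J$, where $u\mapsto u^*$ is the \emph{opposition} of $J$.

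Let $\cD$ be the $2$-Calabi--Yau category of $\Omega$ over $\C$, that is, the category of finite twisted complexes over its graded zigzag algebra. We use the following standard properties; see \cite{HK,ST,BT} and \cite[\S2]{BDL}.
\begin{itemize}
\item $\cD$ is generated by $2$-spherical objects $L_u$, $u\in\Omega$. For $u\ne v$, $\Hom^\bullet(L_u,L_v)$ is $\C^{a_{uv}}$ placed in degree $1$.
\item The $L_u$ are the simple objects of a heart $\cH$ of finite length, for a bounded t-structure with cohomology functors $H^k$.
\item The inverse spherical twists $\sigma_u$, defined by the triangles
\[
\sigma_uX\to X\to \Hom^\bullet(X,L_u)^\vee\otimes L_u ,
\]
are autoequivalences. They satisfy the braid relations and act on classes $[X]\in\bigoplus\mathbb Ze_u$ by the simple reflections. One has $\sigma_uL_u\cong L_u[1]$, and $\sigma_v\sigma_uL_v\cong L_u$ if $a_{uv}=1$.
\item An induced subgraph gives a full subcategory, compatibly with twists. A graph automorphism lifts to an autoequivalence permuting the $L_u$.
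\end{itemize}
For infinite $\Omega$, the category $\cD$ is the union of the categories of the finite subgraphs. The \emph{support} of $X$ is the set of $u$ such that $L_u$ occurs in some $H^kX$.

The defining triangle gives maps $H^k(\sigma_uX)\to H^kX$ whose kernels and cokernels are supported on $u$. So $\sigma_u$ does not change the multiplicity of $L_v$ in any $H^kX$, for $v\neq u$. By Calabi--Yau duality, for $M\in\cH$,
\begin{equation}\label{eq:euler}
(e_u,[M])=\dim\Hom(L_u,M)+\dim\Hom(M,L_u)-\dim\Ext^1(L_u,M).
\end{equation}

The next lemma is of a familiar kind: compare \cite{BKT} for (ii) and \cite{BT} for (iii).

\begin{lemma}\label{lem:top}
Let $J\subset\Omega$ be spherical, $w\in W_J$, $X\in\cD^{\le K}$ and $M=H^KX$.
\begin{enumerate}
\item[(i)] For $v\in\Omega$, the object $\sigma_wL_v$ lies in $\cH$ if $we_v>0$, and in $\cH[1]$ otherwise.
\item[(ii)] We have $\sigma_wX\in\cD^{\le K}$, and $[H^K\sigma_wX]\ge w[M/N]$ for every subobject $N\subset M$ supported on $J$. Equality holds for some $N$. If $\sigma_w=\Delta_J$, it holds for the largest $N$.
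\item[(iii)] $\Delta_J^{-1}X\in\cD^{\le K}$ if and only if $\Hom(M,L_u)=0$ for all $u\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use induction on $\ell(w)$. If $we_v<0$, then $\sigma_wL_v\cong\sigma_{wv}L_v[1]$. If $we_v>0$ and $w\ne1$, choose $u$ with $we_u<0$, and write $w=w'y$ with $y\in W_{\{u,v\}}$ and $w'$ shortest in $wW_{\{u,v\}}$. Since $y\in W_J$, either $y=u$, or $y=vu$ with $a_{uv}=1$. In both cases $\sigma_yL_v$ lies in $\cH$ and is supported on $\{u,v\}$. By induction $\sigma_{w'}$ sends $L_u$ and $L_v$ into $\cH$, and the claim follows.

(ii) By (i), $\sigma_w\cH\subset\cD^{[-1,0]}$. Hence $\sigma_w\cD^{\le0}\subset\cD^{\le0}$ and $\sigma_w^{-1}\cD^{\le0}\subset\cD^{\le1}$. The functor $\Phi=H^0\sigma_w$ is right exact on $\cH$, and $H^K\sigma_wX=\Phi M$. For $Q\in\cH$ we have $[\Phi Q]=w[Q]+[H^{-1}\sigma_wQ]$, which gives the inequality.

Let $N\subset M$ be maximal with $\Phi N=0$, and put $Q=M/N$. Then $\Phi M=\Phi Q$. Also $w[N]\le0$, so $N$ is supported on $J$. Suppose that $E=H^{-1}\sigma_wQ$ is non-zero. Then $E'=\sigma_w^{-1}E[1]$ lies in $\cD^{\le0}$ and has a non-zero map to $Q$, so $H^0E'$ has one too. As $\Phi(H^0E')=H^0(E[1])=0$, the image of this map contradicts the maximality of $N$. Thus $[\Phi M]=w[Q]$. If $\sigma_w=\Delta_J$, then $\Phi$ kills every object supported on $J$, so $N$ is the largest such subobject.

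(iii) The condition $\Delta_J^{-1}X\in\cD^{\le K}$ says that $\Hom(X,\Delta_JL_v[-j])=0$ for all $v$ and all $j>K$. By (i), $\Delta_JL_v$ lies in $\cH$ for $v\notin J$, and is $L_{v^*}[1]$ for $v\in J$. Only the case $v\in J$, $j=K+1$ imposes a condition, and it is the stated one.
\end{proof}

\section{Admissible homomorphisms}

\subsection{Models}

Put $\gamma=\cos(\pi/8)$. Let $\Omega$ be a graph partitioned into \emph{colours} $\Omega_s$, $s\in S$, and put $\Omega_T=\bigcup_{t\in T}\Omega_t$. The connected components of the $\Omega_s$ are the \emph{blocks}. A block is \emph{large} if it has more than one vertex. Given $\eta:\Omega\to\R_{>0}$, define formal sums $\eta_s$ and a function $\mu$ by
\[
\eta_s=\sum_{u\in\Omega_s}\eta(u)e_u,\qquad \mu(u)=\tfrac12(\eta_s,e_u)\quad(u\in\Omega_s).
\]
Thus $\mu=\eta$ on one-vertex blocks. For $v\notin\Omega_s$ we have $-(\eta_s,e_v)=\sum_{u\in\Omega_s}a_{uv}\eta(u)$.

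\begin{definition}
Put $b_{st}=2\cos(\pi/m_{s,t})$ if $m_{s,t}<\infty$. The pair $(\Omega,\eta)$ is a \emph{model} of $S$ if the following hold.
\begin{itemize}
\item[(M1)] The blocks are spherical, and $\eta$ is invariant under their oppositions. The ratio $\mu/\eta$ is bounded below by a positive constant, and $\mu$ takes finitely many values below any given bound.
\item[(M2)] If $s\neq t$, $m_{s,t}<\infty$ and $v\in\Omega_t$, then $-(\eta_s,e_v)=b_{st}\mu(v)$.
\item[(M3)] One of the following holds.

\emph{Exact case.} The equality in (M2) also holds for $m_{s,t}=\infty$, with $b_{st}=2$.

\emph{Soft case.} For $m_{s,t}=\infty$ put $b_{st}=2\gamma$. For each such pair there is a second opposition-invariant function $\tilde\eta$ on $\Omega_{\{s,t\}}$, with associated $\tilde\mu$, such that
\[
\tilde\eta\ge\tfrac34\eta,\qquad \mu/\sqrt2\le\tilde\mu\le\sqrt2\,\mu .
\]
Moreover, for $v\in\Omega_t$, and likewise with $s$ and $t$ exchanged,
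\[
-(\eta_s,e_v)\ge2\gamma\,\mu(v),\qquad -(\tilde\eta_s,e_v)\ge2\tilde\mu(v).
\]
\end{itemize}
\end{definition}

Give $\R^S$ the basis $(\alpha_s)$ and the form with $\langle\alpha_s,\alpha_s\rangle=2$ and $\langle\alpha_s,\alpha_t\rangle=-b_{st}$. Let $V_T$ be the span of the $\alpha_t$, $t\in T$. For a finite combination $d=\sum d_ue_u$, put
\[
|d|=\sum_{s\in S}\Big(\sum_{u\in\Omega_s}\mu(u)d_u\Big)\alpha_s .
\]
Then $(\eta_s,d)\le\langle\alpha_s,|d|\rangle$ for $d\geq 0$. Equality holds, for $d$ of any sign, if the model is exact or if $d$ involves only colours $t$ with $m_{s,t}<\infty$.

Let $r_s$ be the product of the longest elements of the blocks of colour $s$. It sends $\eta_s$ to $-\eta_s$, and $r_sd-d$ is supported on $\Omega_s$. Hence
\begin{equation}\label{eq:refl}
|r_sd|=|d|-(\eta_s,d)\,\alpha_s .
\end{equation}
Write $\Delta_s$ for the corresponding product of the elements $\Delta_J$, over the blocks $J$ of colour $s$.

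\begin{lemma}\label{lem:model}
Let $(\Omega,\eta)$ be a model and $s_1\cdots s_k$ a reduced word of $W_T$.
\begin{enumerate}
\item[(i)] If $T$ is spherical, so is each component $\Pi$ of $\Omega_T$. The product $\Delta_{s_1}\cdots\Delta_{s_k}$, taken in $A_\Pi$, is reduced. It equals $\Delta_\Pi$ if the word represents the longest element of $W_T$.
\item[(ii)] If the model is finite and exact, this product is reduced for every $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be spherical. Choose $\kappa_t>0$ with $\langle\sum_T\kappa_t\alpha_t,\alpha_s\rangle=1$ for $s\in T$, and put $\xi=\sum_T\kappa_t\eta_t$. For $v\in\Omega_T$ we get $(\xi,e_v)=\mu(v)\ge\varepsilon\xi(v)$, for a fixed $\varepsilon>0$. By Lemma \ref{lem:PF}(ii), the finite connected subgraphs of $\Omega_T$ are of type $A$, $D$ or $E$ and of bounded rank. So the components are spherical.

In both cases, \eqref{eq:refl} gives $|r_sd|=s|d|$ for $s\in T$ and $d$ supported on $\Omega_T$. For $u$ of colour $s_i$, the root $r_{s_1}\cdots r_{s_{i-1}}e_u$ therefore has image $\mu(u)s_1\cdots s_{i-1}\alpha_{s_i}>0$, so it is positive. Hence lengths add. For the longest element, the same computation shows that every simple root of $\Pi$ is sent to a negative root.
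\end{proof}

A \emph{framed} model is a model together with an extra, uncoloured vertex $o$, joined by single edges to finitely many vertices. The coordinate at $o$ is ignored in $|d|$. On a given object of the category $\cD$ of $\Omega\cup\{o\}$, all but finitely many factors of $\Delta_s$ act trivially. By Lemma \ref{lem:model}(i), $\sigma_s\mapsto\Delta_s$ defines an action of $A_S$ on isomorphism classes of objects.

If $T$ is spherical, then $A_T$ acts on a given object through a finite union $J$ of components of $\Omega_T$. Under this action $\sigma_w$ becomes a reduced element of $A_J$, and $\Delta_T$ becomes $\Delta_J$. So Lemma \ref{lem:top} applies to the elements $\sigma_w$, $w\in W_T$.

\begin{example}\label{ex:unfold}
The following is a version of the unfolding in \cite{HL}. Let $Q=\prod_m\{1,\dots,m-1\}$, where $m$ runs over the finite labels $m\geq3$ of $\Gamma_{S'}$. On $S'\times Q$, join $(u,i)$ to $(v,j)$
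\begin{itemize}
\item by one edge if $3\le m=m_{u,v}<\infty$, and $i,j$ differ by $1$ in coordinate $m$ and agree elsewhere;
\item by two edges if $m_{u,v}=\infty$ and $i=j$.
\end{itemize}
With $\eta(u,i)=\prod_m\sin(\pi i_m/m)$, this is a finite exact model of $S'$.
\end{example}

By Lemma \ref{lem:model}, the resulting homomorphism $A_{S'}\to A_{S'\times Q}$ preserves reduced elements and sends $\Delta_Y$ to $\Delta_{Y\times Q}$. Its composite with $\varphi_p$ is thus admissible, and is defined by $s\mapsto p(s)\times Q$. It suffices to prove Theorem \ref{thm:main} for this composite. By \cite{VdL} we may also discard the vertices outside $p(S)$.

For the rest of this section we therefore assume that \emph{$\Gamma_{S'}$ has labels in $\{2,3,\infty\}$ and is partitioned into the colours $p(s)$.}

\subsection{Weights in rank two}

If $m_{s,t}=2$, then (L2) shows that no edge joins $p(s)$ to $p(t)$. If $m=m_{s,t}\ge3$, we call the components of $p(s)\cup p(t)$ \emph{pieces}. In a piece, (L2) and (A) give the following, together with the same statement with $s$ and $t$ exchanged.
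\begin{itemize}
\item[(P)] If $u$ has colour $s$ and $k<m$, the alternating product $\cdots r_sr_t$ of $k$ factors sends $e_u$ to a positive root.
\end{itemize}
Taking $k=2$ shows that every vertex of a piece has a neighbour of the other colour. For computations, note that if $u$ lies in a block $J$ of colour $s$, then
\begin{equation}\label{eq:block}
(r_sd)_u=-d_{u^*}+z_u+z_{u^*},\qquad\text{where } z=C_J^{-1}\Big(\sum_{v\notin J}a_{u'v}d_v\Big)_{u'\in J}.
\end{equation}

We fix a \emph{standard weight} on each block. On a block of type $A_3$ it is
\[
\eta=(1+\sqrt2,\ 2+\sqrt2,\ 1+\sqrt2),\qquad \mu=(1/\sqrt2,\ 1,\ 1/\sqrt2),
\]
so that $\eta=4\gamma^2\mu$. On any other block it is determined by $\mu=1$, which means that $\sum\eta(u)e_u$ is the sum of the positive roots. Then $\eta=1$ in type $A_1$, $\eta=2$ in type $A_2$, and $\eta\ge4$ in rank at least $4$.

\begin{lemma}\label{lem:finite}
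A piece $\Pi$ with $m<\infty$ has at most one large block. It carries a positive function $\eta$ that satisfies \textup{(M2)} and is proportional to the standard weight on each block.
\end{lemma}

\begin{proof}
The graph $\Pi$ is of type $A$, $D$ or $E$, and every vertex has a neighbour outside its block. So a large block $J$ is of type $A_2$, or of type $A_3$ centred at the branch vertex. Its two ends $u,u^*$ are not leaves of $\Pi$. By \eqref{eq:block}, the linear form $d\mapsto d_u-d_{u^*}$ is invariant under $r_s$ and $r_t$, hence under the longest element of $\Pi$. So the opposition of $\Pi$ exchanges $u$ and $u^*$. It follows that either $\Pi=A_{2n}$ and $J$ is its central edge, or $\Pi=E_6$ and each vertex of $J$ carries one leaf. In both cases $J$ is the only large block, and the opposition of $\Pi$ preserves the colours.

Write $C_\Pi=C_0-A$, where $C_0$ is the direct sum of the Cartan matrices of the blocks. The matrix $2C_0^{-1}A$ is non-negative and irreducible. Let $\eta$ be its positive eigenvector and $b$ the eigenvalue. Then $A\eta=b\mu$, so $\mu>0$, and (M2) holds with $b$ in place of $b_{st}$. By uniqueness, $\eta$ is invariant under the opposition of $J$. In the case $E_6$, the equations at the vertices of $J$ and at their leaves give $\eta=b^2\mu$ on $J$. So $\eta|_J$ is a positive eigenvector of $C_J$, as is the standard weight. Thus $\eta$ is proportional to the standard weight on every block.

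It remains to compute $b$. Since $C_\Pi\eta=(2-b)\mu$ and $C_\Pi$ is positive definite, $b=2\cos\vartheta$ with $0<\vartheta<\pi/2$. We have $r_s\eta_s=-\eta_s$ and $r_s\eta_t=\eta_t+b\eta_s$, and symmetrically. So the product $\cdots r_sr_t$ of $k$ factors sends $\eta_s$ to a combination of $\eta_s$ and $\eta_t$ with coefficients $\sin(k\vartheta)/\sin\vartheta$ and $\sin((k+1)\vartheta)/\sin\vartheta$. These are non-negative for $k<m$ by (P), and non-positive for $k=m$ by (L2). Hence $\vartheta=\pi/m$.
\end{proof}

\begin{lemma}\label{lem:infinite}
A piece $\Pi$ with $m=\infty$ carries functions $\eta$ and $\tilde\eta$ as in the soft case of \textup{(M3)}, with $\eta$ proportional to the standard weight on each block.
\end{lemma}

\begin{proof}
By (A), $\Pi$ is not spherical. If it has no large block, take for $\eta=\tilde\eta$ the vector given by Lemma \ref{lem:PF}(iii). Assume now that there is a large block.

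On blocks of type $A_3$ we allow two weights besides the standard one:
\[
\text{(I)}\ \ \eta=(3,4,3),\ \mu=(1,1,1);\qquad\qquad
\text{(II)}\ \ \eta=(2,3,2),\ \mu=(\tfrac12,1,\tfrac12).
\]
All three satisfy $\eta\ge3\mu$. Choose one of the three on each block of type $A_3$, and the standard weight on the other large blocks. Then $\eta\ge2$ and $\mu\le1$ on all large blocks.

Let $\Sigma$ be a connected component of the union of the one-vertex blocks. For $v\in\Sigma$ put $n_v=\sum a_{uv}\eta(u)$, summed over the vertices $u$ of large blocks. The vector $n$ is non-zero because $\Pi$ is connected. If $\Sigma$ is spherical, put $\eta|_\Sigma=C_\Sigma^{-1}n$. Otherwise let $\eta|_\Sigma$ be a fixed vector with entries at least $2$ and $C_\Sigma\eta\le0$. Consider the inequality
\begin{equation}\label{eq:supply}
\sum_{v\text{ of the other colour}}a_{uv}\,\eta(v)\ \ge\ 2\mu(u).
\end{equation}
It holds by construction when $u$ is a one-vertex block.

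Let $u$ lie in a large block $J$. Each neighbour $v$ of the other colour has $\eta(v)\ge1$, and $\eta(v)\geq2$ unless $v$ lies in a spherical $\Sigma$. So \eqref{eq:supply} can fail only if $u$ has a single such neighbour $v$, joined by a single edge and lying in a spherical $\Sigma$. In that case $\eta(v)\ge\kappa\,\eta(u)$, where $\kappa=(C_\Sigma^{-1})_{vv}\geq\frac12$. By Lemma \ref{lem:PF}(i), $\kappa\ge\frac23$ if $\Sigma\ne\{v\}$, and $\kappa\ge1$ unless $\Sigma$ is a path ending at $v$. There are three cases.

\emph{$J$ has rank at least $4$.} Then $\eta(v)\ge2$.

\emph{$J$ has type $A_2$.} We may assume that $\Sigma$ is a path with $l$ vertices ending at $v$. If some edge other than $uv$ joins $\Sigma$ to a large block, then $\eta(v)\ge\frac{2l}{l+1}+\frac2{l+1}=2$. If not, let $s$ be the colour of $u$ and apply $r_t,r_s,r_t,\dots$ to $e_u$. By \eqref{eq:block}, the root acquires the vertices of $\Sigma$ one at a time and then loses them. It equals $e_u$ again after $2l+1$ steps, and the next step makes it negative. This contradicts (P).

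\emph{$J$ has type $A_3$.} If $\Sigma\neq\{v\}$, then $\eta(v)\ge\frac23\eta(u)\ge2\mu(u)$. If $\Sigma=\{v\}$ and $v$ has a second neighbour, then $\eta(v)\ge2$. There remains the case where $v$ is a leaf of $\Pi$, so that $\eta(v)=\eta(u)/2$. We then call $u$ \emph{exposed}.

So \eqref{eq:supply} holds at every vertex that is not exposed. With (I) it also holds at an exposed middle vertex, and with (II) at an exposed end. No block has both. Indeed, let $e_1,e_2,e_3$ be its simple roots, and let $f_1,f_2$ be those of leaves at the exposed vertices $1$ and $2$. Applying $r_t,r_s,\dots$ to $e_1$ gives successively
\begin{gather*}
e_1+f_1,\quad e_1+e_2+f_1,\quad e_1+e_2+f_2,\quad e_1+e_2+f_2,\\
e_1+e_2+f_1,\quad e_1+f_1,\quad e_1,\quad -e_3,
\end{gather*}
contrary to (P).

Define $\tilde\eta$ by choosing (I) on the blocks of type $A_3$ whose middle vertex is exposed, and (II) on the others. It satisfies \eqref{eq:supply} everywhere. Define $\eta$ by choosing the standard weights and then dividing by $\gamma$ the values at the leaves attached to exposed vertices. For such a leaf $v$, attached to $u$, we get $\eta(u)=2\gamma\,\eta(v)$ and $\eta(v)=2\gamma\,\mu(u)$. Elsewhere \eqref{eq:supply} still holds.

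Finally we compare the two functions. On large blocks $\tilde\mu/\mu\in[1/\sqrt2,\sqrt2]$, and $\tilde\eta/\eta$ lies between $2/(1+\sqrt2)$ and $3/(1+\sqrt2)$. The latter bounds pass to the components $\Sigma$, up to a factor $\gamma$ at the modified leaves. Since $2\gamma/(1+\sqrt2)>3/4$ and $3/(1+\sqrt2)<\sqrt2$, the lemma follows.
\end{proof}

\subsection{A categorical realization}

\begin{proposition}\label{prop:realize}
Let $Y\subset S'$, let $Z=\{s\mid p(s)\subset Y\}$, and let $g\in A_S$ satisfy $\varphi_p(g)\in A_Y$. There is a framed soft model of $S$ in which $gL_o\cong L_o$ and $o$ has a neighbour of each colour $s\notin Z$.
\end{proposition}

\begin{proof}
\emph{A covering.} Let $\eta^0$ denote the standard weights. The weight of a piece $\Pi$, given by Lemma \ref{lem:finite} or \ref{lem:infinite}, restricts to $\kappa(\Pi,J)\eta^0$ on each block $J\subset\Pi$, for some constant $\kappa(\Pi,J)>0$. Define a graph $\Omega'$ on $S'\times\R_{>0}$ as follows, for every $\tau>0$.
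\begin{itemize}
\item An edge $uu'$ inside a block lifts to an edge from $(u,\tau)$ to $(u',\tau)$.
\item An edge $uv$ between two blocks $J,J'$ of a piece $\Pi$ lifts to an edge from $(u,\tau\kappa(\Pi,J))$ to $(v,\tau\kappa(\Pi,J'))$.
\end{itemize}
Give $(u,\tau)$ the colour of $u$ and the weight $\tau\eta^0(u)$. Each piece of $\Omega'$ is then a copy of a piece of $\Gamma_{S'}$, with its weight multiplied by a constant. We multiply $\tilde\eta$ by the same constant. So $\Omega'$ satisfies (M2) and the soft case of (M3), but not the last condition of (M1).

The projection $\Omega'\to\Gamma_{S'}$ is a covering. Hence $\Omega'$, coloured by $S'$ and with constant weight $1$, is an exact model of $S'$. For each $s\notin Z$, choose $u_s\in p(s)\setminus Y$ and join $o$ to $(u_s,1)$. Then $A_{S'}$ acts, and $A_Y$ fixes $L_o$. By Lemma \ref{lem:model}(i), $\varphi_p(\sigma_s)$ acts as $\Delta_s$. So if we fix a word for $g$ and apply the corresponding $\Delta_s^{\pm1}$ to $L_o$, we return to $L_o$.

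\emph{Modification far from the frame.} This computation uses only finitely many blocks. Let $\mathcal B$ be a finite set of blocks containing all those that meet, or are adjacent to, the support of an object occurring in it. Let $\Omega_1$ be the union of the blocks in $\mathcal B$ and of the pieces that meet them, keeping only the edges of these blocks and pieces. The computation is unchanged in any graph obtained from $\Omega_1\cup\{o\}$ by attaching new vertices away from $\mathcal B$ and $o$.

Let $J$ be a block of $\Omega_1$ of colour $s$, and let $m=m_{s,t}\ge3$. Either $J$ lies in one of the retained $\{s,t\}$-pieces, or it has no neighbour of colour $t$. In the second case $J\notin\mathcal B$, and we attach a new piece along $J$ as follows.
\begin{itemize}
\item If $m=\infty$, add one vertex of colour $t$ and weight $\max_J\mu$, joined to each vertex of $J$ by two edges. Take $\tilde\eta=\eta$ on this piece.
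\item If $m<\infty$ and $J$ is large, add a new copy of the $\{s,t\}$-piece of $\Omega'$ through $J$. Its other blocks are single vertices, by Lemma \ref{lem:finite}.
\item If $m<\infty$ and $J=\{v_1\}$, add a path $v_1,\dots,v_{m-1}$ of alternating colours, with $\eta(v_j)=\eta(v_1)\sin(j\pi/m)/\sin(\pi/m)$.
\end{itemize}
Repeat this indefinitely with the new blocks, which are all single vertices. The resulting graph is locally finite, satisfies (M2) and (M3), and has finitely many large blocks. Each value of $\mu$ is one of finitely many positive numbers, multiplied by factors taken from a finite subset of $[1,\infty)$. So (M1) holds.
\end{proof}

\section{Injectivity of admissible homomorphisms}

\subsection{Residues and heights}

Fix a framed model of $S$, exact or soft, and an integer $K\ge0$. The \emph{chambers} are the elements of
\[
\cC_K=\{c\in A_S\mid cL_o\in\cD^{\le K}\}.
\]
For a chamber $c$, put $M_c=H^K(cL_o)$ and $x(c)=|[M_c]|\in\R^S_{\ge0}$. By Lemma \ref{lem:top}, $\sigma_sc$ is again a chamber, and $x(\sigma_sc)$ differs from $x(c)$ only in coordinate $s$. The multiplicity of $L_o$ in $M_c$ is $1$ if $K=0$, and $0$ otherwise. Put $\nu_s=-(\eta_s,e_o)\ge0$ if $K=0$, and $\nu_s=0$ otherwise. Then
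\begin{equation}\label{eq:slack}
(\eta_s,[M_c])\le\langle\alpha_s,x(c)\rangle-\nu_s .
\end{equation}

Call $T\subset S$ \emph{tame} if $\langle\,,\rangle$ is positive definite on $V_T$. In an exact model this means that $T$ is spherical. In a soft model, the classification of finite Coxeter groups shows that each component of $T$ is either spherical or a pair with label $\infty$, which we call a \emph{soft pair}.

A \emph{residue} of tame type $T$ is a connected component $R$ of the graph on $\cC_K$ with edges $\{c,\sigma_tc\}$, $t\in T$. Residues, ordered by inclusion of both sets and types, form a poset $\cP_K$. If $T$ is spherical, $R$ is the whole intersection of $\cC_K$ with a coset $A_Tc$, because this intersection is an upper set in a lattice.

The coordinates of $x(c)$ outside $T$ are constant on $R$. Let $h_R\in\R^S$ be the vector that has these coordinates outside $T$ and satisfies $\langle\alpha_t,h_R\rangle=\nu_t$ for $t\in T$. By Lemma \ref{lem:PF}(i), $h_R\ge0$. Put
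\[
\hgt(R)=\sum_{s\in S}(h_R)_s,\qquad y(c)=y_R(c)=x(c)-h_R\in V_T\quad(c\in R).
\]
By (M1), only finitely many heights lie below any given bound.

Let $R'\le R$ have type $U$, and let $c\in R'$. The vector $h_{R'}-h_R\in V_T$ is orthogonal to $V_U$ and agrees with $y_R(c)$ outside $U$. By Lemma \ref{lem:PF}(i),
\begin{equation}\label{eq:down}
\hgt(R')-\hgt(R)=\sum_{t\in T\setminus U}\kappa_t\,y_R(c)_t,\qquad\text{with all }\kappa_t>0.
\end{equation}

Suppose that $T=T_1\sqcup T_2$ with no edge between $T_1$ and $T_2$, and let $R_i$ be the residue of type $T_i$ through $c\in R$. For $a_i\in A_{T_i}$, the multiplicities in the cohomology of $a_1a_2cL_o$ outside $\Omega_{T_1}$ are those of $a_2cL_o$, and symmetrically. So $(a_1c,a_2c)\mapsto a_1a_2c$ identifies $R$ with $R_1\times R_2$, and $y_R$ with $(y_{R_1},y_{R_2})$.

\begin{lemma}\label{lem:panel}
Let $\zeta$ be a combination of the $e_u$, $u\in\Omega_s$, that is opposition-invariant and satisfies $(\zeta,e_u)\ge0$ for $u\in\Omega_s$. If $c\in\cC_K$ and $n\ge1$, then
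\[
(\zeta,[M_c])+(\zeta,[M_{\sigma_s^nc}])\ge0.
\]
\end{lemma}

\begin{proof}
Put $M'=M_{\sigma_s^{n-1}c}$. There is a map $M'\to M_c$ whose kernel and cokernel are supported on $\Omega_s$. Let $N$ be the largest subobject of $M'$ supported on $\Omega_s$. It contains the kernel, so $[M_c]-[M'/N]$ is non-negative and supported on $\Omega_s$. By Lemma \ref{lem:top}(ii), $[M_{\sigma_s^nc}]=r_s[M'/N]$. Therefore
\[
(\zeta,[M_{\sigma_s^nc}])=-(\zeta,[M'/N])\ge-(\zeta,[M_c]).\qedhere
\]
\end{proof}

\subsection{The local structure of a residue}

Let $R$ be a residue of type $T$. A chamber $c\in R$ is \emph{low} if $y(c)$ has a negative coordinate. Two chambers of $R$ are \emph{linked} if, for some $t\in T$, they lie in the same residue of type $T\setminus\{t\}$ and their common coordinate $y_t$ is negative.

Suppose first that $T$ is spherical. By Lemmas \ref{lem:top}(iii) and \ref{lem:meet}, $R$ is closed under meets. Let $(\omega_t)$ be the basis of $V_T$ dual to $(\alpha_t)$. A \emph{point} is a pair $(R',\lambda)$, where $\lambda=\sum\lambda_t\omega_t$ is dominant and $R'\le R$ has type $\{t\mid\lambda_t=0\}$. Put $f(R',\lambda)=\langle\lambda,y(c)\rangle$, for any $c\in R'$.

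For $c\in R$, the \emph{apartment} $\iota_c$ sends $\theta=w^{-1}\lambda\in V_T$, with $w\in W_T$ and $\lambda$ dominant, to the point $(R',\lambda)$ with $\sigma_wc\in R'$. This does not depend on the choice of $w$. Put $F_c=f\circ\iota_c$.

\begin{lemma}\label{lem:apt}
Let $T$ be spherical, $c\in R$, $s\in T$ and $c^+=\sigma_sc$. Write $\theta_s$ for the orthogonal projection of $\theta\in V_T$ on $\alpha_s^\perp$.
\begin{enumerate}
\item[(i)] $F_c$ is convex and positively homogeneous.
\item[(ii)] If $\langle\theta,\alpha_s\rangle\ge0$, then $\iota_{c^+}(\theta)=\iota_c(s\theta)$. If $\langle\theta,\alpha_s\rangle\le0$, then $F_{c^+}(\theta)\ge F_{c^+}(\theta_s)$.
\item[(iii)] If $T$ is connected, $F_{c^+}\ge0$ and $F_{c^+}(-\alpha_s)=0$, then $F_{c^+}(\omega_s)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a class $d$, define $\pi(d)\in V_T$ by $\langle\alpha_t,\pi(d)\rangle=(\eta_t,d)$ for all $t\in T$. Then $\pi(d)=|d|$ if $d$ is supported on $\Omega_T$, and $\pi(r_td)=t\pi(d)$ by \eqref{eq:refl}. The vector $z=y(c)-\pi[M_c]$ is dominant by \eqref{eq:slack}. It depends only on the coordinates of $[M_c]$ outside $\Omega_T$, so it is constant on $R$. Lemma \ref{lem:top}(ii) now gives
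\begin{equation}\label{eq:support}
F_c(\theta)=\max_N\ \langle\theta,\pi[M_c/N]\rangle+\max_{w\in W_T}\langle\theta,wz\rangle ,
\end{equation}
where $N$ runs over the subobjects of $M_c$ supported on $\Omega_T$. This proves (i).

(ii) If $\langle\theta,\alpha_s\rangle\ge0$, we can write $\theta=w^{-1}\lambda$ with $w\alpha_s>0$, and then $\sigma_wc^+=\sigma_{ws}c$. This is the first assertion.

For the second, we treat the two terms of \eqref{eq:support} separately. The last term is convex and $s$-invariant, so it satisfies the inequality. For the first term, put $M=M_{c^+}$. By Lemma \ref{lem:top}(iii), $M$ has no quotient $L_u$ with $u\in\Omega_s$. Among the $N$ that attain the maximum at $\theta_s$, choose a maximal one. Then $M/N$ has no subobject $L_u$ with $u\in\Omega_s$, because $\langle\theta_s,\pi(e_u)\rangle=0$. By \eqref{eq:euler},
\[
\langle\alpha_s,\pi[M/N]\rangle=(\eta_s,[M/N])\le0.
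\]
As $\theta-\theta_s$ is a non-positive multiple of $\alpha_s$, the inequality follows.

(iii) By the proof of (ii), both terms of \eqref{eq:support} for $c^+$ are non-negative at $-\alpha_s$, so both vanish there. The orbit $W_Tz$ has sum zero, so it is orthogonal to $\alpha_s$. Since $V_T$ is irreducible, $z=0$. The vanishing of the first term gives $(\eta_s,[M/N])\ge0$ for every $N$.

Given $N$, let $N'/N$ be the largest subobject of $M/N$ supported on $\Omega_s$, and put $Q=M/N'$. For $u\in\Omega_s$, \eqref{eq:euler} gives $(e_u,[Q])=-\dim\Ext^1(L_u,Q)$. Since $(\eta_s,[Q])\ge0$, all these groups vanish, and by duality so do the groups $\Ext^1(Q,L_u)$. Hence $N'/N$ is a direct summand of $M/N$, and so a quotient of $M$. This forces $N'=N$.

Thus no $M/N$ has a simple subobject of colour $s$. Applying this along composition series, we see that no $N$ has a composition factor of colour $s$. By \eqref{eq:support}, $F_{c^+}(\pm\omega_s)=\pm y(c^+)_s$. Both values are non-negative, so both are zero.
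\end{proof}

By (ii), if $F_{c^+}$ takes a negative value, then the apartments of $c^+$ and $c$ share a point where $f<0$. A low chamber $c$ has $F_c(\omega_t)<0$ for some $t$. By induction,
\begin{equation}\label{eq:descend}
\text{if $c$ is low and $c_0\le c$ in $R$, then $F_{c_0}$ takes a negative value.}
\end{equation}

\begin{proposition}\label{prop:local}
Let $R$ be a residue of tame type $T$.
\begin{enumerate}
\item[(i)] Any two low chambers of $R$ are joined by a chain of linked chambers.
\item[(ii)] If $R'\le R$ satisfies $h_{R'}=h_R$ and contains no low chamber, then $R$ contains no low chamber.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $|T|$, the case $T=\emptyset$ being trivial. In (ii) we may assume that $R'\neq R$.

\emph{Case 1: $T$ is disconnected.} Write $R=R_1\times R_2$. Assertion (ii) holds factor by factor. If $c_1$ is low in $R_1$, all the chambers $(c_1,c_2)$ are linked. So by induction the chambers whose first component is low form one class under chains, and likewise for the second component. If both classes are non-empty, they meet. This gives (i).

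\emph{Case 2: $T=\{s\}$.} Lemma \ref{lem:panel} with $\zeta=\eta_s$, together with \eqref{eq:slack}, gives $y(c)_s+y(c')_s\ge0$ for distinct $c,c'\in R$. Both assertions follow.

\emph{Case 3: $T$ is spherical and connected, and $|T|\ge2$.} The chambers in the residue of a point where $f<0$ are linked to one another. Along a segment of an apartment, successive faces have nested residues. Since the set $\{F_c<0\}$ is convex, the negative points of one apartment determine a single class under chains. By Lemma \ref{lem:apt}(ii), this class does not change when $c$ is lowered in $R$. Two low chambers therefore both belong to the class of the apartment of their meet. This proves (i).

For (ii), call a point $(R'',\lambda)$ \emph{stable} if $\lambda\ne0$, $f(R'',\lambda)=0$, and $R''$ contains no low chamber. Then $y_t=0$ on $R''$ whenever $\lambda_t>0$, so $h_{R''}=h_R$. By hypothesis there is a stable point with residue $R'$. If $\iota_c(\theta)$ is stable, then $F_c\ge0$ near $\theta$, hence everywhere by convexity.

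In such an apartment, stability is locally constant on $\{F_c=0\}\setminus\{0\}$. Indeed, let $\theta'$ be close to $\theta$ in this set. The residue of $\theta'$ is contained in that of $\theta$, so $\theta'$ is stable if $\theta$ is. The converse is (ii) for the residue of $\theta$, which has smaller rank because $\theta\ne0$.

We claim that if the apartment of $c^+=\sigma_sc$, with $c\in R$, contains a stable point $\iota_{c^+}(\theta)$, then the apartment of $c$ contains one too. This is clear if $\langle\theta,\alpha_s\rangle\ge0$. Otherwise put $\theta'=\theta_s$ if $\theta_s\ne0$, and $\theta'=\omega_s$ if $\theta_s=0$. By Lemma \ref{lem:apt}, $F_{c^+}$ vanishes on the segment $[\theta,\theta']$. This segment avoids $0$; in the second case this is because $\omega_s$ is not proportional to $\alpha_s$. So $\iota_{c^+}(\theta')$ is stable, and it lies in the apartment of $c$.

Now let $c\in R'$, let $c'\in R$, and let $c_0$ be their meet. By the claim, the apartment of $c_0$ contains a stable point, so $F_{c_0}\ge0$. By \eqref{eq:descend}, $c'$ is not low.

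\emph{Case 4: $T=\{s,t\}$ is a soft pair.} Form the connected bipartite graph whose vertices are the rank one residues in $R$ and whose edges are the chambers of $R$. On a vertex of type $T\setminus\{r\}$, the quantities $x_r$, $y_r$ and $\tilde x_r=\sum_{u\in\Omega_r}\tilde\mu(u)[M_c]_u$ are constant. Along a path $v_0,\dots,v_n$ without backtracking, denote their values by $x_i$, $y_i$ and $\tilde x_i$. Write $h_s,h_t$ for the coordinates of $h_R$ on $T$, and put
\[
\beta_s=\nu_s+\sum_{q\notin T}b_{sq}x_q=2h_s-2\gamma h_t\ge0 .
\]
Define $\beta_t$ symmetrically.

Apply Lemma \ref{lem:panel} to two consecutive edges of the path, first with $\zeta=\eta_r$ and then with $\zeta=\tilde\eta_r$, where $\{r\}$ is the type of $v_i$. By (M3), for $0<i<n$,
\begin{equation}\label{eq:tree}
y_{i-1}+y_{i+1}\ge2\gamma\,y_i,\qquad\qquad
\tilde x_{i-1}+\tilde x_{i+1}-2\tilde x_i\ge\tfrac34\beta_r .
\end{equation}

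We claim that no such path with $n\ge2$ has $y_0\le0$, $y_n<0$, and $y_i\ge0$ for $0<i<n$. Suppose that one does, and put $[j]=\sin(j\pi/8)/\sin(\pi/8)$. The first inequality in \eqref{eq:tree} gives
\[
y_{n-j}\ge[j]\,y_{n-1}-[j-1]\,y_n>0\qquad\text{for }2\le j\le\min(n,8),
\]
because each excess in it is propagated with coefficients $[k]\ge0$, $k\le 7$. Hence $n\ge9$.

Let $h=\max(h_s,h_t)$, which is positive since $y_n<0$. From $\beta_s,\beta_t\ge0$ we get $\min(h_s,h_t)\ge\gamma h$, and so $\beta_s+\beta_t\ge2(1-\gamma^2)h$. Thus $(\tilde x_i)$ is convex, and two consecutive second differences have sum at least $D=\frac32(1-\gamma^2)h$. Moreover $\tilde x_i\ge\gamma h/\sqrt2$ for $0<i<n$, whereas $\tilde x_0,\tilde x_n\le\sqrt2\,h$.

Choose $k$ minimizing $\tilde x_k$ among $0<k<n$. One end of the path is at distance at least $5$ from $v_k$. Going towards it, the first five increments of $\tilde x$ are at least $0,0,D,D,2D$, and the later ones are non-negative. The value at that end is therefore at least
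\[
\big(\gamma/\sqrt2+6(1-\gamma^2)\big)h>1.53\,h>\sqrt2\,h .
\]
This contradiction proves the claim.

By the claim, a shortest path between two vertices with $y<0$ has $y<0$ at all its vertices. This gives (i). In (ii), $R'$ is either a vertex with $y=0$ all of whose neighbours have $y\ge0$, or an edge with $y=0$ at both ends. If some vertex had $y<0$, take a shortest path from $R'$ to the set of such vertices, preceded by the edge $R'$ in the second case. This path would contradict the claim.
\end{proof}

\subsection{Injectivity}

A residue $R$ is a \emph{sink} if it has no low chamber and $\langle\alpha_r,h_R\rangle\le\nu_r$ for all $r\in S$. The \emph{key} of a residue of type $T$ is $(\hgt(R),-|T|)$. Keys are well ordered lexicographically. The \emph{descending link} of $R$ is the set of residues that are comparable with $R$ and have smaller key. Paths and connectedness in $\cP_K$ refer to the comparability graph.

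\begin{lemma}\label{lem:link}
If $R$ is not a sink, its descending link is connected. If $R$ is a sink, every residue comparable with $R$ has height at least $\hgt(R)$, and is a sink in case of equality.
\end{lemma}

\begin{proof}
The descending link consists of a lower part, formed by the $R'<R$ with $\hgt(R')<\hgt(R)$, and an upper part, formed by the $R'>R$ with $\hgt(R')\le\hgt(R)$. Each element of one part is comparable with each element of the other.

By \eqref{eq:down}, the lower part is empty if $R$ has no low chamber. For a low chamber $c$, it contains the residue $R_c$ through $c$ of type $\{t\in T\mid y(c)_t\ge0\}$. If $y(c)_t<0$, it also contains the residue of type $T\setminus\{t\}$ through $c$, which contains $R_c$. By \eqref{eq:down} again, every element of the lower part is contained in a residue of this last kind. So the lower part is connected, by Proposition \ref{prop:local}(i).

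Put $\delta_r=\langle\alpha_r,h_R\rangle-\nu_r$, which vanishes on $T$, and put $P=\{r\mid\delta_r>0\}$. For each tame $T'\supset T$ there is exactly one residue $R'\ge R$ of type $T'$. The vector $h_R-h_{R'}\in V_{T'}$ has product $\delta_r$ with $\alpha_r$ for $r\in T'$. Hence
\begin{equation}\label{eq:up}
\hgt(R)-\hgt(R')=\sum_{r\in T'}\kappa'_r\delta_r,\qquad\text{with all }\kappa'_r>0 .
\end{equation}
If $T''\supset T$ is tame and $\delta\ge0$ on $T''$, then $T''\cup P$ is tame. Indeed, each of its components either lies in $T''$ or meets $P$, and in the second case Lemma \ref{lem:PF}(ii) applies to the restriction of $h_R$.

Suppose that $P\ne\emptyset$. Then $T\cup P$ is the type of a residue above $R$ of strictly smaller height. If $T'$ is a type in the upper part, then $T''=\{r\in T'\mid\delta_r\ge0\}$ strictly contains $T$, and
\[
T'\supset T''\subset T''\cup P\supset T\cup P
\]
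is a path in the upper part. So the upper part is non-empty and connected. If $R$ is not a sink, one of the two parts is thus non-empty and connected, and the first assertion follows.

If $R$ is a sink, then \eqref{eq:down} and \eqref{eq:up} show that a comparable residue $R'$ has $\hgt(R')\ge\hgt(R)$, with equality only if $h_{R'}=h_R$. In that case $R'$ has no low chamber. This is clear if $R'<R$, and it is Proposition \ref{prop:local}(ii) if $R'>R$.
\end{proof}

\begin{proposition}\label{prop:morse}
Two residues of height at most $a$ in the same component of $\cP_K$ are joined by a path of residues of height at most $a$. A sink has the least height in its component.
\end{proposition}

\begin{proof}
Finite multisets of keys are well ordered by comparing their largest elements first. Choose a path between the two residues whose multiset of keys is least. Suppose that its term $R$ of largest key has height greater than $a$.

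If $R$ is not a sink, its two neighbours on the path lie in its descending link. Joining them inside that link lowers the multiset, which is impossible. If $R$ is a sink, Lemma \ref{lem:link} shows that its neighbours are sinks of the same height, and so on up to the ends of the path. This is impossible too.

For the second assertion, note that a path starting at a sink $R$, with heights at most $\hgt(R)$, consists of sinks of height $\hgt(R)$.
\end{proof}

\begin{proposition}\label{prop:connected}
The poset $\cP_K$ is connected for every $K\ge0$.
\end{proposition}

\begin{proof}
Every element of $A_S$ is connected to $1$ in $\cP_K$ for $K$ large. So it suffices to show that if $K\ge1$, and $c\in\cC_{K-1}$ is connected to $1$ in $\cP_K$, then it is connected to $1$ in $\cP_{K-1}$.

For $K\geq1$, the set $\cC_{K-1}$ consists of the chambers of $\cC_K$ with $x=0$. So the residues $\{1\}$ and $\{c\}$ have height $0$. By Proposition \ref{prop:morse} they are joined by a path of residues of height $0$.

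Let $R$ be a residue of height $0$ and type $T$, so that $x$ vanishes outside $T$ on $R$. Decompose $R$ as a product over the components $T_j$ of $T$. Then $R\cap\cC_{K-1}$ is the product of the zero sets of the $T_j$-coordinates of $x$ in the factors.
\begin{itemize}
\item If $T_j$ is spherical, the part of a top cohomology object $M_{c'}$, $c'\in R$, that is supported on $\Omega_{T_j}$ is a direct summand. By Lemma \ref{lem:top}(ii), applying $\Delta_{T_j}$ kills it. So the zero set is a non-empty upper set in a lattice, and it is connected.
\item If $T_j$ is a soft pair, take a path without backtracking whose first and last edges lie in the zero set. By \eqref{eq:tree}, $\tilde x$ is convex along it. It is also non-negative and vanishes at both ends, so it vanishes throughout. The zero set is therefore empty or connected.
\end{itemize}
Hence any two chambers of $R\cap\cC_{K-1}$ are connected in $\cP_{K-1}$.

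Moreover, if $R'\le R$ both have height $0$ and $R$ meets $\cC_{K-1}$, then so does $R'$. Indeed, each factor of $R'$ is either of spherical type or a factor of $R$. Starting from $\{1\}$, we find that every residue of the path meets $\cC_{K-1}$, and that consecutive ones do so in a common chamber. The result follows.
\end{proof}

\begin{corollary}\label{cor:stab}
In a framed model, let $Z$ be the set of colours that are not adjacent to $o$. Take $K=0$. If $g\in\cC_0$ and $x(g)=0$, then $g\in A_Z$. In particular this holds if $gL_o\cong L_o$.
\end{corollary}

\begin{proof}
By Propositions \ref{prop:morse} and \ref{prop:connected}, $\{1\}$ and $\{g\}$ are joined by a path of residues of height $0$. If such a residue $R$ has type $T$, then $h_R=0$, so $\nu_t=0$ for all $t\in T$. This means that $T\subset Z$. So the whole path lies in $A_Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
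The inclusion $\varphi_p(A_Z)\subset A_Y$ is clear. Conversely, if $\varphi_p(g)\in A_Y$, then $g\in A_Z$ by Proposition \ref{prop:realize} and Corollary \ref{cor:stab}. Injectivity is the case $Y=\emptyset$.
\end{proof}

Some condition such as (A) is needed. The weaker axiom (L3$'$) considered in \cite[\S2]{God} asks only that $p(s)\cup p(t)$ be non-spherical when $m_{s,t}=\infty$. It suffices for $\varphi_p$ to respect least common multiples, but not for injectivity.

\begin{example}
Let $A_S$ be free on $\sigma_s,\sigma_t,\sigma_r$, and let $A_{S'}=F(a,b)\times F(c,d)\times F(e,f)$ be a product of three free groups. Put $p(s)=\{a,c\}$, $p(t)=\{b,e\}$ and $p(r)=\{d,f\}$. Then (L0)--(L2) and (L3$'$) hold. The images of $[\sigma_s,\sigma_t]$ and $[\sigma_s,\sigma_r]$ are $[a,b]$ and $[c,d]$, which commute. So $\varphi_p$ is not injective. This answers Question 1 of \cite{God} in the negative.
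\end{example}

Our method requires the generators to be sent to elements of the form $\Delta_Y$, and it leaves the following open.

\begin{question}
Are the symmetric QF-injective lcm-homomorphisms of \cite[Th\'eor\`eme 2.10]{God} always injective?
\end{question}

\subsection{Fixed subgroups}

We use the spherical case of Theorem \ref{thm:fixed} in the following form \cite{Mic,Cr2}: if $T\subset S'$ is spherical and $G$-stable, then the subgroup of $A_T$ fixed by $G$ is generated by the elements $\Delta_O$, for the $G$-orbits $O\subset T$.

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
The map $\varphi$ is injective by Theorem \ref{thm:main}, and its image $B$ is fixed by $G$. Let $g\in A_{S'}$ be fixed by $G$. We must show that $g\in B$.

Apply the constructions of this section to $A_{S'}$, using the exact model of Example \ref{ex:unfold} with $o$ joined to every vertex. The group $G$ acts on this framed graph and preserves $\eta$. Hence each $\cC_K$ is $G$-stable and $x$ is $G$-equivariant.

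Let $K\ge0$ be least such that $Bg$ meets $\cC_K$. Among the residues of $G$-stable type that meet $Bg$, choose one of least height. Call it $R$, let $T$ be its type, and let $c\in R\cap Bg$. We show that $R$ is a sink.

The vector $h_R$ is $G$-invariant, so the set $P$ in the proof of Lemma \ref{lem:link} is $G$-stable. If it were non-empty, the residue of type $T\cup P$ through $c$ would have smaller height. So $P=\emptyset$.

Suppose that $R$ has a low chamber. The group $G$ acts on the lattice $A_Tc$ and preserves $R$. Let $c_0\in R$ be the meet of the $G$-orbit of that chamber; it is fixed by $G$. The function $F_{c_0}$ is convex and $G$-invariant, and it takes a negative value by \eqref{eq:descend}. By averaging, $F_{c_0}(\theta)<0$ for some $G$-fixed $\theta$. Write $\theta=w^{-1}\lambda$ with $\lambda$ dominant and $w$ shortest. Both are unique, so both are fixed by $G$. Then $c_1=\sigma_wc_0$ is a low chamber fixed by $G$. By the spherical case, $c_1c^{-1}\in B$. The residue $R_{c_1}$ from the proof of Lemma \ref{lem:link} thus meets $Bg$, has $G$-stable type, and has smaller height than $R$. This is a contradiction.

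So $R$ is a sink. Since $\{1\}$ has height $0$, Propositions \ref{prop:morse} and \ref{prop:connected} give $\hgt(R)=0$. If $K\ge1$, then $M_c$ is supported on $\Omega_T$, and Lemma \ref{lem:top}(ii) gives $\Delta_Tc\in Bg\cap\cC_{K-1}$, contrary to the choice of $K$. Hence $K=0$. Every $\nu_s$ is then positive, so $T=\emptyset$ and $x(c)=0$. By Corollary \ref{cor:stab}, $c=1$, and therefore $g\in B$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDL} A. Bapat, A. Deopurkar, A. M. Licata, \emph{A Thurston compactification of the space of stability conditions}, arXiv:2011.07908.

\bibitem{BKT} P. Baumann, J. Kamnitzer, P. Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. Inst. Hautes \'Etudes Sci. 120 (2014), 113--205.

\bibitem{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres 4, 5 et 6}, Hermann, 1968.

\bibitem{BT} C. Brav, H. Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. 351 (2011), 1005--1017.

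\bibitem{BS} E. Brieskorn, K. Saito, \emph{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. 17 (1972), 245--271.

\bibitem{Cas} A. Castella, \emph{Admissible submonoids of Artin--Tits monoids}, J. Pure Appl. Algebra 212 (2008); arXiv:0804.0704.

\bibitem{Cr1} J. Crisp, \emph{Injective maps between Artin groups}, in Geometric Group Theory Down Under (Canberra, 1996), de Gruyter, 1999, 119--137.

\bibitem{Cr2} J. Crisp, \emph{Symmetrical subgroups of Artin groups}, Adv. Math. 152 (2000), 159--177.

\bibitem{CP} J. Crisp, L. Paris, \emph{The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group}, Invent. Math. 145 (2001), 19--36.

\bibitem{Del} P. Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. 17 (1972), 273--302.

\bibitem{God} E. Godelle, \emph{Morphismes injectifs entre groupes d'Artin-Tits}, Algebr. Geom. Topol. 2 (2002), 519--536.

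\bibitem{HL} E. Heng, A. M. Licata, \emph{Stability conditions and Artin--Tits groups}, arXiv:2412.15919.

\bibitem{HK} R. S. Huerfano, M. Khovanov, \emph{A category for the adjoint representation}, J. Algebra 246 (2001), 514--542.

\bibitem{JV} O. Jones, N. Vaskou, \emph{Fixed subgroups in Artin groups}, arXiv:2407.11839.

\bibitem{VdL} H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.

\bibitem{Mic} J. Michel, \emph{A note on words in braid monoids}, J. Algebra 215 (1999), 366--377.

\bibitem{Mu} B. M\"uhlherr, \emph{Coxeter groups in Coxeter groups}, in Finite Geometry and Combinatorics, Cambridge Univ. Press, 1993, 277--287.

\bibitem{O1} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint, 23 September 2026, \texttt{github.com/openai/math}.

\bibitem{O2} OpenAI, \emph{Parabolic intersections in Artin groups}, preprint, 23 September 2026, \texttt{github.com/openai/math}.

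\bibitem{Par} L. Paris, \emph{Artin monoids inject in their groups}, Comment. Math. Helv. 77 (2002), 609--637.

\bibitem{ST} P. Seidel, R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001), 37--108.

\end{thebibliography}

\end{document}
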